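\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\vp{\varepsilon}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\cW{{\mathcal W}}
\def\fp{{\mathfrak p}}

\begin{document}
\allowdisplaybreaks
\title{Equilateral sets in Banach spaces without the Schur property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Banach space which fails the Schur property, or merely its
quantitative version. We prove that $X$ contains an infinite equilateral
set. In particular, every infinite dimensional reflexive space contains
one. We also show that the converse fails, even for separable spaces and
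even after renorming.
\end{abstract}

\maketitle

\section{Introduction}\label{S:0}

A set in a Banach space is \emph{equilateral} if all distances between its
distinct points are equal. Brass \cite{B} and Dekster \cite{D} showed that
an infinite dimensional space has equilateral sets of every finite size.
It need not have an infinite one, as Terenzi \cite{T1},\cite{T2} discovered
by renorming $\ell_1$. Further examples were found among renormings of
$\ell_1$-sums of finite dimensional spaces \cite{GM} and of $\ell_1([0,1])$
\cite{KW}. Two general positive results are known. Mercourakis and
Vassiliadis \cite{MV} found an infinite equilateral set in every space
containing an isomorphic copy of $c_0$, and Freeman, Odell, Sari and
Schlumprecht \cite{FOSS} found one in every infinite dimensional uniformly
smooth space. The second result depends on the particular norm, and does
not cover all equivalent norms on $\ell_2$. Koszmider and Ryduchowski
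\cite[Question 27(1)]{KR} asked whether some infinite dimensional reflexive
space has no infinite equilateral set.

We show that one normalized weakly null sequence is enough to produce an
infinite equilateral set. In fact less is needed. For a bounded sequence
$(x_n)$ in $X$ let
$$\omega(x_n)=\sup_{x^*\in B_{X^*}}\limsup_{n\to\infty}|x^*(x_n)|.$$
The space $X$ has the \emph{quantitative Schur property} if there is a
constant $C$ such that
\begin{equation}\label{E:Schur}
\limsup_{n\to\infty}\|x_n\|\le C\,\omega(x_n)\quad\text{for all bounded
sequences $(x_n)$ in $X$.}
\end{equation}
This isomorphic invariant was introduced by Kalenda and Spurn\'y
\cite{KS}. See \cite[Section 5]{K} for the form \eqref{E:Schur} and for
the equivalence, up to constants, with the strong Schur property. It is
strictly stronger than the Schur property \cite[Example 1.4]{KS}. Our main
result, Theorem \ref{T:main}, is that \emph{every Banach space without an
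infinite equilateral set has the quantitative Schur property}. So the
question on reflexive spaces has a negative answer, and every space without
an infinite equilateral set is hereditarily $\ell_1$. In Section \ref{S:5}
we show that no single constant $C$ serves for all such spaces. We also
disprove the natural converse, by giving a separable space with the
quantitative Schur property which has an infinite equilateral set in every
equivalent norm. We do not obtain an isomorphic characterization of the
spaces which can be renormed to have no infinite equilateral set.

As in \cite{FOSS}, we perturb points which are equilateral in the limit.
In place of the Inverse Mapping Theorem we use a fixed point theorem. Fixed
point arguments for equilateral sets appear in \cite{B}, \cite{D},
\cite{SV} and \cite{MV}, for norms close to those of $\ell_2^n$,
$\ell_\infty^n$ or $c_0$. The $c_0$ theorem of \cite{MV} is used in our
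proof. All spaces are real, and a complex space may be regarded as a real
one.

\section{Asymptotic flatness}\label{S:1}

Our substitute for smoothness is that convex functions grow slowly in
certain asymptotic directions, at a dense set of points. In this section we
set up notation for iterated limits and identify such directions.

A \emph{family} is a bounded family $z=(z_i)_{i\in I}$ in $X$ together with
an ultrafilter $\cU$ on $I$. Limits are taken along $\cU$, and ``for most
$i$'' means for all $i$ in a member of $\cU$. We often use that a pointwise
limit of uniformly Lipschitz functions is uniform on compact sets. We put
$$D(z)=\lim_i\lim_l\|z_i-z_l\|.$$
A family $v$ is \emph{null} if $\lim_i x^*(v_i)=0$ for all $x^*\in X^*$. In
that case, considering a subgradient at $x$ gives
\begin{equation}\label{E:lsc}
\lim_i f(x+v_i)\ge f(x)\quad\text{for all $x\in X$ and all convex Lipschitz
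$f:X\to\R$.}
\end{equation}

An ultrafilter $p$ on $X$ which contains a bounded set $A$ is called
\emph{bounded}, and we regard it as the family $(x)_{x\in A}$. Conversely,
the image of $\cU$ under a family is a bounded ultrafilter. For bounded
ultrafilters $p,q$ and $a\in\R$, define $ap$ and $p*q$ by
$$\lim_{x\to ap}F(x)=\lim_{x\to p}F(ax),\qquad
\lim_{x\to p*q}F(x)=\lim_{x\to p}\lim_{y\to q}F(x+y).$$
This is an ultrafilter form of the convolution of types \cite{KM}. The
product is associative, and products of null ultrafilters are null. We
write $p^{*n}$ for the $n$-fold product, where the empty product is the
principal ultrafilter at $0$. We also write $\|p\|=\lim_{x\to p}\|x\|$ and
$\|x+p\|=\lim_{y\to p}\|x+y\|$. Thus $D(p)=\|p*(-p)\|$. For fixed $q$, the
function
\begin{equation}\label{E:cont}
p\mapsto\|p*q\|=\lim_{x\to p}\|x+q\|
\end{equation}
is continuous on the compact space of ultrafilters on any ball of $X$.

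\begin{lem}\label{L:prod}
Let $q_1,\dots,q_N$ be null ultrafilters and let $y=q_1*\dots*q_N$.
\begin{enumerate}
\item[(a)] The formula $|c|=\|c_1q_1*\dots*c_Nq_N\|$ defines a seminorm on
$\R^N$ which does not increase when a coordinate is replaced by $0$. So
deleting factors does not increase the norm of a product.
\item[(b)] There is $f\in\R^N$ with $\sum_j f_j=\|y\|$ and
$\sum_j f_jc_j\le|c|$ for all $c\in\R^N$. For each such $f$, each $j\le N$
and each $a\in\R$,
$$\|aq_j*y\|\ge\|y\|+af_j-\sum_{i\le j}f_i.$$
\end{enumerate}
\end{lem}

\begin{proof}
An iterated limit of seminorms is a seminorm. To remove the $j$th factor,
fix the earlier variables, take the limits in the later ones, and apply
\eqref{E:lsc} in the $j$th. This proves (a). The vector $f$ exists by the
Hahn--Banach Theorem. Let $c=(0,\dots,0,a,1,\dots,1)$, with $a$ in place
$j$. By (a), $\|aq_j*y\|\ge|c|\ge\sum_i f_ic_i$, which proves (b).
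\end{proof}

Given $\delta>0$, we call a family $v$ \emph{$\delta$-flat} if for every
convex $1$-Lipschitz function $f:X\to\R$ the set
$$\Big\{x\in X:\ \lim_i f(x+sv_i)\le f(x)+\delta s\text{ for some }s>0\Big\}$$
is dense in $X$. If $v$ is $\delta$-flat and $a\ne0$, then $av$ is
$|a|\delta$-flat. For $a<0$ this is seen by considering $f(-x)$.

\begin{lem}\label{L:flat}
Let $\delta>0$.
\begin{enumerate}
\item[(a)] A bounded ultrafilter $p$ with $\|p^{*n}\|<n\delta$ for some $n$
is $\delta$-flat.
\item[(b)] Let $(x_n)$ be a bounded sequence with $\omega(x_n)<\delta$, and
let $p$ be the image under $(x_n)$ of a free ultrafilter on $\N$. Then $p$
and $\frac12(p*(-p))$ are $\delta$-flat.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a family $v$ is not $\delta$-flat. Then there are a convex
$1$-Lipschitz function $f$ and an open ball $O$, with center $x_0$, such that
\begin{equation}\label{E:steep}
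\lim_i f(x+sv_i)\ge f(x)+\delta s\quad\text{for all $x\in O$ and $s\ge0$.}
\end{equation}
If $v=p$ and $s>0$ is small, we may apply \eqref{E:steep} $n$ times starting
from $x_0$. This gives $s\|p^{*n}\|\ge n\delta s$, and (a) follows.

For (b), let $v$ be either $(x_n)_n$ or $(\frac12(x_n-x_m))_{(n,m)}$, the
latter with the product ultrafilter. Let $A_k$ be the set of indices whose
entries are at least $k$. Choose $\vp>0$ with $\delta-\vp>\omega(x_n)$, and
$r>0$ with $r\sup_i\|v_i\|$ less than the radius of $O$. By
\eqref{E:steep} we can inductively choose $i_k\in A_k$ so that
$$f(x+sv_{i_k})\ge f(x)+\delta s-\vp r2^{-k}$$
for all $s\in[0,r]$ and all $x$ in the compact set
$x_0+r\operatorname{conv}\{0,v_{i_1},\dots,v_{i_{k-1}}\}$. For a convex
combination $u$ of the $v_{i_k}$, summing these inequalities gives
$$r\|u\|\ge f(x_0+ru)-f(x_0)\ge(\delta-\vp)r.$$
Hence there is $x^*\in B_{X^*}$ with $x^*(v_{i_k})\ge\delta-\vp$ for all
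$k$. This is impossible, as $\omega(v_{i_k})\le\omega(x_n)$.
\end{proof}

\section{A metric version of the Poincar\'e--Miranda Theorem}\label{S:2}

The next lemma reduces our problem to inequalities. It suffices to find a
new point, and a small motion of the old points which takes each of them
from too near the new point to too far from it.

\begin{lem}\label{L:Miranda}
Let $(S,d)$ be a complete metric space, let $G\subset S$ be open, and let
$\lambda>0$. Suppose that for every compact $K\subset G$, possibly empty,
and every $\vp>0$ there are $b\in G$ and a continuous map
$H:K\times[0,1]\to S$ such that for all $x\in K$ and $t\in[0,1]$,
$$d(H(x,t),x)\le\vp\quad\text{and}\quad d(H(x,0),b)<\lambda<d(H(x,1),b).$$
Then there is a sequence $(x_j)$ in $S$ with $d(x_j,x_m)=\lambda$ for all
$j\ne m$.
\end{lem}

\begin{proof}
Let $K_1=\emptyset$ and $\gamma_0=1$. Given a compact set $K_m\subset G$ and
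$\gamma_0,\dots,\gamma_{m-1}>0$, choose
$0<\vp_m\le2^{-m}\min_{l<m}\gamma_l$ so that $G$ contains the closed
$\vp_m$-neighborhood of $K_m$. Apply the hypothesis to $K_m$ and $\vp_m$ to
obtain $b_m$ and $H_m$. By compactness there is $\gamma_m>0$ with
\begin{equation}\label{E:margin}
d(H_m(x,0),b_m)<\lambda-\gamma_m,\quad d(H_m(x,1),b_m)>\lambda+\gamma_m
\quad\text{for $x\in K_m$.}
\end{equation}
Put $K_{m+1}=H_m(K_m\times[0,1])\cup\{b_m\}$, a compact subset of $G$. Note
that $\sum_{l>m}\vp_l\le\gamma_m/2$.

Let $Q$ be the Hilbert cube of all arrays $t=(t_{jm})_{1\le j<m}$ with
entries in $[0,1]$. Define $x_j^m(t)\in K_{m+1}$ for $m\ge j$ by
$$x_j^j(t)=b_j,\qquad x_j^m(t)=H_m(x_j^{m-1}(t),t_{jm})\quad(m>j).$$
As $m\to\infty$, these converge uniformly to a continuous map
$x_j:Q\to S$. For $j<m$, both $d(x_j(t),x_j^m(t))$ and $d(x_m(t),b_m)$ are
at most $\gamma_m/2$. So, by \eqref{E:margin}, the function
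$$F_{jm}(t)=d(x_j(t),x_m(t))-\lambda$$
is negative when $t_{jm}=0$ and positive when $t_{jm}=1$. By Schauder's
Theorem the map
$$t\mapsto\big(\max\{0,\min\{1,t_{jm}-F_{jm}(t)\}\}\big)_{j<m}$$
has a fixed point $t\in Q$. At this point $F_{jm}(t)>0$ would force
$t_{jm}=0$, and $F_{jm}(t)<0$ would force $t_{jm}=1$. Hence $F_{jm}(t)=0$
for all $j<m$.
\end{proof}

\section{Constructing an equilateral set}\label{S:3}

We now apply Lemma \ref{L:Miranda} on a level set of the function
$x\mapsto\lim_i\|x-z_i\|$. Moving an old point in the direction $z_i$ will
bring it nearer to the new point. To move it further away we use a second
family $v$, which contributes to $D(z)$ but is almost flat. Alternative
(F2) below is needed only in Section \ref{S:5}.

\begin{prop}\label{P:crit}
Let $z$ and $v$ be null families with the same index set and ultrafilter.
Let $\lambda=D(z)$, let $\eta,\kappa>0$, and let $\delta=\eta^2\kappa/64$.
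Suppose that
$$\lim_i\|z_i\|\le(1-\eta)\lambda\quad\text{and}\quad D(z-v)\le\lambda-\kappa,$$
and that one of the following holds.
\begin{enumerate}
\item[(F1)] $v$ is $\delta$-flat.
\item[(F2)] $\lim_i\lim_l\lim_m\|z_i-Tv_l-z_m\|<\lambda+\delta T$ for some
$T>0$.
\end{enumerate}
Then $X$ contains an infinite equilateral set.
\end{prop}

\begin{proof}
We have $\lambda\ge\kappa>0$. Dividing $z$, $v$, $\kappa$ and $\delta$ by
$\lambda$, we assume that $\lambda=1$. Note that $\eta<1$. Constants in
$O(\cdot)$ depend only on $\eta$ and on bounds for the two families.

Let $\tau(x)=\lim_i\|x-z_i\|$. This function is convex and $1$-Lipschitz,
and $\tau(0)\le1-\eta$. The convex set $\{\tau\le1\}$ lies between
$\eta B_X$ and $2B_X$. Its Minkowski functional $\mu$ is therefore
sublinear, $\eta^{-1}$-Lipschitz, and positive except at $0$. Put
$$S=\{\tau=1\}=\{\mu=1\},\qquad \pi(y)=y/\mu(y)\quad(y\ne0).$$
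The map $\pi$ is Lipschitz on the $\eta/2$-neighborhood of $S$. By convexity
of $\tau$ along rays, $\mu(y)-1$ and $\tau(y)-1$ have the same sign, and
\begin{equation}\label{E:gauge}
|\mu(y)-1|\le|\tau(y)-1|/\eta.
\end{equation}
Since $\lim_i\tau(z_i)=1$, the convex Lipschitz function
$\nu(a)=\lim_i\mu(z_i-av_i)$ satisfies $\nu(0)=1$. For small $a>0$ put
$\theta(a)=1/\nu(a)$ and, for most $i$, put $b_i(a)=\pi(z_i-av_i)$. Then
$\theta(a)=1+O(a)$, and
\begin{equation}\label{E:bi}
\lim_i\|b_i(a)-\theta(a)(z_i-av_i)\|=0,\qquad\lim_i\|b_i(a)-z_i\|=O(a).
\end{equation}
We distinguish two cases.

\smallskip
\noindent\emph{Case A.} $\nu(a)\le1-\kappa a/8$ for some $a>0$, and hence,
by convexity, for all smaller $a>0$.

\noindent\emph{Case B.} $\nu(a)>1-\kappa a/8$ for all $a>0$.
\smallskip

Let $G$ be the set of $x\in S$ satisfying (i) and (ii) below and, in Case
B, also (iii).
\begin{enumerate}
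\item[(i)] $\|x\|<1-\eta/2$.
\item[(ii)] $\lim_i\mu(x-sv_i)<1+\eta\kappa s/32$ for some $s>0$.
\item[(iii)] $\lim_i\|x-z_i+sv_i\|<1-\kappa s/4$ for some $s>0$.
\end{enumerate}
Each condition defines an open subset of $S$. The left sides of (ii) and
(iii) are convex in $s$ and equal $1$ at $s=0$, so each inequality persists
when $s>0$ is decreased.

\smallskip
\noindent\emph{Step 1. If $a>0$ is small, then $b_i(a)\in\overline G$ for
most $i$.}

By \eqref{E:bi}, $b_i(a)$ satisfies (i) for most $i$. In Case B we check
(iii) with $s=a$. Write $w_i=z_i-av_i$ and $\theta=\theta(a)$. Convexity of
$D$ gives $D(w)\le1-\kappa a$, and for small $a$ we also have
$\lim_i\|w_i\|\le1-\kappa a$. If $\theta\le1$, then
$$\lim_i\lim_l\|\theta w_i-w_l\|\le\theta D(w)+(1-\theta)\lim_l\|w_l\|
\le1-\kappa a.$$
If $\theta>1$, then $\theta-1\le\kappa a/4$ by the assumption of Case B,
and the same double limit is at most $D(w)+\theta-1\le1-3\kappa a/4$. So
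$b_i(a)$ satisfies (iii) for most $i$.

It remains to consider (ii). Note that $\delta/\eta=\eta\kappa/64$. Under
(F1), apply the flatness of $-v$ to $\eta\mu$. For a dense set of $y\ne0$
there is $s>0$ with $\lim_i\mu(y-sv_i)\le\mu(y)+\delta s/\eta$. Dividing by
$\mu(y)$ shows that $\pi(y)$ satisfies (ii). Thus (ii) holds on a dense
subset of $S$, which suffices because (i) and (iii) are open conditions.
Under (F2), \eqref{E:gauge} gives
$\lim_i\lim_l\mu(z_i-Tv_l)<1+\delta T/\eta$. By \eqref{E:bi}, for small $a$
and most $i$, the point $b_i(a)$ then satisfies (ii) with $s=T$.

\smallskip
\noindent\emph{Step 2. Decreasing the distance.}

Fix a compact set $K\subset G$. For $x\in K$ let
$N(\alpha,\beta)=\lim_i\|\alpha x-\beta z_i\|$. This function is convex. It
equals $1$ at $(1,1)$, and is at most $1-\eta/2$ at the other three corners
of the unit square. Hence
\begin{align}
N(\alpha,\beta)&\le1-(1-\alpha\beta)\eta/2&&(0\le\alpha,\beta\le1),
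\label{E:N1}\\
N(1,\beta)&\ge1+(\beta-1)\eta/2&&(\beta\ge1).\label{E:N2}
\end{align}
Let $0<r<1/2$ be small. By \eqref{E:lsc}, $\rho=\lim_i\mu(x+rz_i)\ge1$, and
so $\rho^{-1}(1-r/\rho)\le1-r$. By \eqref{E:N1},
\begin{equation}\label{E:short}
\lim_i\|\pi(x+rz_i)-z_i\|=N(1/\rho,1-r/\rho)\le1-r\eta/2
\quad\text{for $x\in K$.}
\end{equation}

\smallskip
\noindent\emph{Step 3. Increasing the distance.}

We claim that for each sufficiently small $s>0$ there is $a\in(0,s]$ with
\begin{equation}\label{E:long}
\lim_i\|\pi(x-sv_i)-b_i(a)\|\ge1+\eta\kappa s/64\quad\text{for $x\in K$.}
\end{equation}
By compactness, for all small $s$ the inequality in (ii), and in Case B the
one in (iii), holds at every $x\in K$. Using also \eqref{E:lsc}, the number
$\rho=\lim_i\mu(x-sv_i)$ satisfies
$$0\le1-1/\rho\le\eta\kappa s/32.$$

In Case A take $a=s$. Then $\theta=\theta(s)\ge1+\kappa s/8$ and
$\theta-1/\rho=O(s)$. By \eqref{E:bi} and \eqref{E:N2}, the left side of
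\eqref{E:long} is
\begin{align*}
\lim_i\|x/\rho-\theta z_i+(\theta-1/\rho)sv_i\|
&\ge N(1,\theta)-(1-1/\rho)\|x\|-O(s^2)\\
&\ge1+\eta\kappa s/16-\eta\kappa s/32-O(s^2).
\end{align*}
This proves \eqref{E:long} for small $s$.

In Case B, (iii) and convexity give
$\lim_i\|x-sv_i-z_i\|\ge1+\kappa s/4$. For small $s$ we have
$\|x-sv_i\|\le2$, so replacing $x-sv_i$ by $\pi(x-sv_i)$ changes this limit
by at most $\kappa s/16$. Choosing $a\in(0,s]$ with
$\lim_i\|b_i(a)-z_i\|<\kappa s/16$ gives \eqref{E:long}.

\smallskip
\noindent\emph{Step 4. Conclusion.}

Given $\vp>0$, choose $r$ small, then $s$ much smaller, and then $a$ as in
Step 3. We may assume that Step 1 applies and that
$\lim_i\|b_i(a)-z_i\|<r\eta/4$. We may also assume that the maps
$$H_i(x,t)=\pi\big(x+(1-t)rz_i-tsv_i\big),\qquad(x,t)\in K\times[0,1],$$
are defined and satisfy $\|H_i(x,t)-x\|\le\vp$. The limits in
\eqref{E:short} and \eqref{E:long} are uniform on $K$. So there is an index
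$i$ with $b_i(a)\in\overline G$ and
$$\|H_i(x,0)-b_i(a)\|<1<\|H_i(x,1)-b_i(a)\|\quad\text{for all $x\in K$.}$$
By compactness, these inequalities remain true when $b_i(a)$ is replaced by
a sufficiently close point $b\in G$. Lemma \ref{L:Miranda} now gives an
infinite equilateral subset of $S$.
\end{proof}

\section{Spaces without infinite equilateral sets}\label{S:4}

If $(z_n)$ is a normalized weakly null sequence with $D(z)>1$, then
Proposition \ref{P:crit} applies with $v=z$. In general we cannot count on
such a sequence, and we work instead with limits of flat ultrafilters.

Let $\cB$ be the compact space of ultrafilters on $2B_X$. We regard every
bounded ultrafilter of norm at most $1$ as an element of $\cB$. Let
$\cF_\delta$ be the set of $\delta$-flat null $p\in\cB$ with $\|p\|\le1$,
and put
$$\cW=\bigcap_{\delta>0}\overline{\cF_\delta}.$$
The set $\cW$ is compact, and its elements are null and have norm at most $1$.

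\begin{lem}\label{L:square}
Suppose that $X$ has no infinite equilateral set, and let $p\in\cW$. Then
$\|p^{*n}\|/n\to0$ and $p*p\in\cW$.
\end{lem}

\begin{proof}
Let $u_0=p$ and $u_{k+1}=u_k*(-u_k)$. We first show that
\begin{equation}\label{E:log}
\|u_{k+1}\|\le\|u_k\|+2\quad\text{for all $k\ge0$.}
\end{equation}
Suppose that $y=u_{k+1}$ violates this. Write $y$ as a product of factors
$\pm p$, take $f$ as in Lemma \ref{L:prod}(b), and let $j$ be the first
index with $f_j\ne0$. Applying that lemma with
$a=2\operatorname{sign}f_j$, we find a sign $\sigma$ and $\kappa>0$ with
$$\|2\sigma p*y\|>\|y\|+\kappa.$$
Put $\eta=\kappa/(2\|y\|)$ and $\delta=\eta^2\kappa/64$. By the continuity
of \eqref{E:cont}, there is $q\in\cF_{\delta/2}$ with
$\|2\sigma q*y\|>\|y\|+\kappa$.

Consider the families $z_{(x,x')}=2\sigma x+x'$ and $v_{(x,x')}=2\sigma x$,
where $x\to q$ and then $x'\to u_k$. Both are null, and $v$ is
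$\delta$-flat. We have $D(z-v)=\|y\|$ and $\lim\|z\|\le2+\|u_k\|<\|y\|$. By
Lemma \ref{L:prod}(a),
$$\lambda=D(z)=\|2\sigma q*u_k*(-2\sigma q)*(-u_k)\|
\ge\|2\sigma q*y\|>\|y\|+\kappa.$$
Since $\lambda\le2\|y\|$, we also have
$\lim\|z\|\le\lambda-\kappa\le(1-\eta)\lambda$. Proposition \ref{P:crit}
gives an infinite equilateral set. This contradiction proves \eqref{E:log}.

For $k\ge1$, the product $u_k$ has $2^{k-1}$ factors $+p$. Hence
$\|p^{*2^{k-1}}\|\le\|u_k\|\le2k+1$. The sequence $\|p^{*n}\|$ is
subadditive, so $\|p^{*n}\|/n\to0$. Both $\|u_1^{*n}\|$ and
$\|(p*p)^{*n}\|$ are at most $2\|p^{*n}\|$. By Lemma \ref{L:flat}(a), the
ultrafilters $u_0$, $u_1$ and $p*p$ are $\delta$-flat for every $\delta>0$.
Proposition \ref{P:crit} with $z=v=u_k$ now shows that $D(u_k)\le\|u_k\|$
for $k=0,1$. As $u_2=p*(-p)*(-p)*p$, we obtain
$$\|p*p\|\le\|u_2\|\le\|u_1\|\le\|u_0\|\le1.$$
Thus $p*p\in\cF_\delta$ for all $\delta>0$.
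\end{proof}

We next use the inclusion $p*p\in\cW$ to produce a copy of $c_0$. Arguments
which obtain $c_0$ from isometric information of this kind go back to Elton
and Odell \cite{EO} and Odell and Schlumprecht \cite{OS}; see also
\cite{FOSZ}. The use of Ramsey theory below follows a lemma of Johnson
employed in \cite{EO}.

\begin{lem}\label{L:zero}
If $X$ has no infinite equilateral set, then $\|p\|=0$ for all $p\in\cW$.
\end{lem}

\begin{proof}
Suppose that $p\in\cW$ and $\|p\|>0$. Write $e_F=\sum_{k\in F}e_k$. We can
inductively choose $e_k\in2B_X$ with $\|e_k\|\ge\|p\|/2$ and
$$\|e_F+e_k+p^{*n}\|<\|e_F+p^{*(n+1)}\|+2^{-k}$$
for all $F\subset\{1,\dots,k-1\}$ and $0\le n\le k$. Telescoping gives
$\|e_F\|\le\|p^{*n}\|+1$ whenever $|F|=n\le\min F$. Since
$\|p^{*n}\|/n\to0$, the sequence $(e_k)$ is weakly null. After scaling and
passing to a subsequence, it is a seminormalized basic sequence in $B_X$.
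Let $\beta$ be its basis constant.

Consider the infinite subsets of $\N$ all of whose finite initial segments
$F$ satisfy $\|e_F\|\le2\beta$. They form a closed set. By the
Galvin--Prikry Theorem \cite{GP}, there is an infinite $M\subset\N$ such
that either all infinite subsets of $M$ belong to this set or none does. In
the first case $\|e_F\|\le2\beta$ for all finite $F\subset M$, so
$(e_k)_{k\in M}$ is equivalent to the unit vector basis of $c_0$. But every
Banach space containing an isomorphic copy of $c_0$ has an infinite
equilateral set \cite[Theorem 2]{MV}. So the second case holds. Let $\cT$
be the tree of finite $F\subset M$ such that $\|e_{F'}\|\le2\beta$ for all
initial segments $F'$ of $F$, ordered by end extension. Then $\cT$ is well
founded, and it contains
$$\Sigma=\{F\subset M:\ 0<|F|<\infty,\ \|e_F\|\le2\}.$$

Let $\cK$ be the set of ultrafilters $\fp$ on $\Sigma$ along which
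$\min F\to\infty$ and whose image under $F\mapsto e_F$ belongs to $\cW$.
This set is compact. By Lemma \ref{L:flat}(b) it contains every free
ultrafilter concentrated on singletons. For $\fp\in\cK$, let $\fp*\fp$
consist of the collections $A$ of finite sets for which
$$A_F=\{E\in\Sigma:\ \max F<\min E,\ F\cup E\in A\}$$
belongs to $\fp$ for $\fp$-most $F$. This is an ultrafilter, and its image
is the square of the image of $\fp$. By Lemma \ref{L:square} it contains
$\Sigma$ and, regarded as an ultrafilter on $\Sigma$, belongs to $\cK$.

For nonempty $A\subset\Sigma$, let $\operatorname{rk}(A)$ be the ordinal
rank of the root in the well founded tree of all initial segments of
members of $A$. Put $d(\fp)=\min\{\operatorname{rk}(A):A\in\fp\}$. The sets
$\{\fp\in\cK:d(\fp)\ge\alpha\}$ are closed and nested. By compactness, $d$
attains a maximum at some $\fp\in\cK$. Let $A\in\fp*\fp$ with
$A\subset\Sigma$, and choose $F\in\Sigma$ with $A_F\in\fp$. The map
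$E\mapsto F\cup E$ embeds the tree of $A_F$ in the tree of $A$, sending the
root to the nonempty node $F$. Hence
$\operatorname{rk}(A)>\operatorname{rk}(A_F)\ge d(\fp)$. It follows that
$d(\fp*\fp)>d(\fp)$, a contradiction.
\end{proof}

The main theorem now follows by compactness.

\begin{thm}\label{T:main}
Let $X$ be a Banach space which fails the quantitative Schur property.
Then $X$ contains an infinite equilateral set.
\end{thm}

\begin{proof}
Let $0<\delta<1/2$. Since \eqref{E:Schur} fails for $C=1/\delta$, passing
to a subsequence and normalizing gives a sequence $(x_n)$ of unit vectors
with $\omega(x_n)<\delta$. Let $p$ be the image of a free ultrafilter under
this sequence. Then $q=\frac12(p*(-p))$ is null, and $q\in\cF_\delta$ by
Lemma \ref{L:flat}(b). Testing against a norming functional of $x_n$ gives
$\lim_m\|x_n-x_m\|\ge1-\delta$, so $\|q\|\ge1/4$. The compact sets
$\{q\in\overline{\cF_\delta}:\|q\|\ge1/4\}$ are thus nonempty, and they
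decrease as $\delta$ decreases. So $\cW$ has an element of norm at least
$1/4$, and Lemma \ref{L:zero} completes the proof.
\end{proof}

\begin{cor}
Every Banach space containing a normalized weakly null sequence contains an
infinite equilateral set. This applies to every infinite dimensional
reflexive space and, more generally, to every space with an infinite
dimensional closed subspace containing no isomorphic copy of $\ell_1$.
\end{cor}

\begin{proof}
The first statement is immediate from Theorem \ref{T:main}. By Rosenthal's
$\ell_1$ Theorem, an infinite dimensional space without $\ell_1$ contains a
separated weakly Cauchy sequence. Its normalized consecutive differences
are weakly null.
\end{proof}

\section{Two examples}\label{S:5}

We first show that the absence of infinite equilateral sets gives no
universal bound on the constant in \eqref{E:Schur}. The norm and the
argument are variants of those of Terenzi, as presented in \cite{KW}.

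\begin{prop}
Let $0<\delta\le1$, let $|x|=(\sum_k4^{-k}x(k)^2)^{1/2}$, and equip
$\ell_1$ with the equivalent norm
$$\|x\|=\max\{\|x\|_\infty,\delta\|x\|_1\}+|x|.$$
This space has no infinite equilateral set, and \eqref{E:Schur} fails in it
for every $C<1/\delta$.
\end{prop}

\begin{proof}
The unit vectors have norm at least $1$, and a sum of $N$ distinct ones has
norm at most $\max\{1,\delta N\}+1$. So $\omega(e_n)\le\delta$, which gives
the second assertion.

Suppose that $(x_n)$ is equilateral with distance $\lambda>0$. After passing
to a subsequence and translating, we have $x_n\to0$ coordinatewise,
$\|x_n\|_\infty\to a$ and $\delta\|x_n\|_1\to b$. Then $|x_n|\to0$, and
$$\lambda=\lim_m\|x_n-x_m\|
=\max\{\|x_n\|_\infty,\ a,\ \delta\|x_n\|_1+b\}+|x_n|$$
for all $n$. Letting $n\to\infty$ gives $\lambda=\max\{a,2b\}$. Some $x_n$
is nonzero, so $\lambda>a$, and thus $\lambda=2b$. It follows that
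$\delta\|x_n\|_1+|x_n|=b$ for all large $n$. Fix a large $n$. For all large
$m$ we have $\|x_n-x_m\|_\infty+|x_n-x_m|<\lambda$, and hence
$$2b=\delta\|x_n-x_m\|_1+|x_n-x_m|
\le\delta\|x_n\|_1+\delta\|x_m\|_1+|x_n|+|x_m|=2b.$$
Since $|\cdot|$ is strictly convex, $x_m$ is a multiple of $x_n$. So
$x_m\to0$ in norm, contradicting $b>0$.
\end{proof}

Our second example disproves the converse of Theorem \ref{T:main}. It is in
the spirit of the spaces of \cite{AM}, in which sequences and arrays have
different asymptotic behavior. Call a collection $A$ of nonempty finite
intervals of $\N$ \emph{admissible} if any two of its members either are
disjoint or have the same minimum. For a finitely supported function $x$ on
the set of all such intervals, put
$$\|x\|_Y=\sup\Big\{\sum_{I\in A}|x(I)|:\ A\text{ admissible}\Big\}.$$
Let $Y$ be the completion, and let $(e_I)$ be its unit vectors.

\begin{thm}\label{T:converse}
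The separable space $Y$ has the quantitative Schur property, and it
contains an infinite equilateral set in every equivalent norm.
\end{thm}

\begin{proof}
For admissible $A$, the restriction $R_A:Y\to\ell_1(A)$ has norm at most
$1$. Let $(x_j)$ be bounded with $\limsup_j\|x_j\|_Y>3c>0$. Passing to a
subsequence, choose finite admissible collections $A_j$ with
$\|R_{A_j}x_j\|_1>3c$. For $t\in\N$, split $A_j$ into the intervals
contained in $[1,t]$, those containing both $t$ and $t+1$, and those
contained in $(t,\infty)$.

Suppose that for every $t$ the third part carries more than $c$ of
$\|R_{A_j}x_j\|_1$ for infinitely many $j$. Then we can select infinitely
many such parts, each to the right of the previous ones, and their union is
admissible. Otherwise, for some $t$, one of the first two parts carries
more than $c$ for infinitely many $j$. There are only finitely many
possible first parts. Each second part lies in one of the $t$ admissible
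collections $\{[k,n]:n\ge k\}$ with $k\le t$. So in either case there is an
admissible $A$ with $\limsup_j\|R_Ax_j\|_1\ge c$. The space $\ell_1$
satisfies \eqref{E:Schur} with $C=1$, by \cite{KS} and
\cite[Proposition 5.1]{K}. Hence $\omega(x_j)\ge c$, and $Y$ satisfies
\eqref{E:Schur} with $C=3$.

Now let $\|\cdot\|$ be an equivalent norm on $Y$. Using a free ultrafilter
on $\N$, define null ultrafilters $v_k$ and $p$ by
$$\lim_{x\to v_k}F(x)=\lim_n\lim_mF(e_{[k,n]}-e_{[k,m]}),\qquad
\lim_{x\to p}F(x)=\lim_k\lim_{x\to v_k}F(x).$$
Let $L$ be a common bound for their norms, and put $u_n=(p*(-p))^{*n}$. The
definition of admissibility gives
\begin{equation}\label{E:array}
\|u_n\|_Y=4n,\qquad\|(\pm v_{k_1})*\dots*(\pm v_{k_r})\|_Y=2
\quad\text{for distinct $k_1,\dots,k_r$.}
\end{equation}
So, by subadditivity, $\gamma=\lim_n\|u_n\|/n=\inf_n\|u_n\|/n$ is positive.
We will apply Proposition \ref{P:crit} with $\eta=1/4$ and $\kappa=1$, so
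that $\delta=1/1024$. Put $a=8(2L+2)/\gamma$, and choose $T$ with
$\delta T>2aL+\gamma/4$.

Let $W$ be the set of finite, possibly empty, products of factors
$\pm Tav_k$ with distinct indices $k$. By \eqref{E:array},
$B=\sup_{w\in W}\|w\|$ is finite. Define
$$\Phi(n)=\sup_{w\in W}D(u_n*w).$$
Deleting two factors from $u_n*(-u_n)$ leaves $u_{2n-1}$. Hence
$$(2n-1)\gamma\le D(u_n)\le\Phi(n)\le2\|u_n\|+2B,$$
and $\Phi(n)/n\to2\gamma$. We may therefore fix $n\ge2$ such that
\begin{equation}\label{E:n}
\Phi(n)-\Phi(n-1)\ge\tfrac74\gamma,\qquad
\|u_n\|+B+aL\le\tfrac54\gamma n\le\tfrac34(2n-1)\gamma.
\end{equation}
Choose $w\in W$ so that $y=u_n*w*(-u_n)*(-w)$ satisfies
$\|y\|\ge\Phi(n)-\gamma/4$.

Expand $y$ into its factors $\pm p$ and $\pm Tav_k$, and take $f$ as in
Lemma \ref{L:prod}(b). The entries of $f$ corresponding to $-u_n$ have sum
at most $\|u_n\|$. So for one of the $n$ pairs $(-p)*p$ making up $-u_n$,
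the two entries have sum at most $5\gamma/4$. Deleting this pair and the
first two factors of $y$ leaves a product of norm
$D(u_{n-1}*w)\le\Phi(n-1)$. It follows that
$$f_1+f_2\ge\|y\|-\Phi(n-1)-\tfrac54\gamma\ge\gamma/4.$$
Thus $f_j\ge\gamma/8$ for some $j\le2$, while $|f_1|,|f_2|\le L$. Lemma
\ref{L:prod}(b) gives a sign $\sigma$ with $\|\sigma ap*y\|\ge\|y\|+2$. By
the definition of $p$, there is an index $k$ not occurring in $w$ such that
$v=\sigma av_k$ satisfies $\|v*y\|\ge\|y\|+1$.

Let $z=v*u_n*w$. As in Lemma \ref{L:square}, regard $z$ and $v$ as families
on a product index set, so that $z-v$ has image $u_n*w$. Then
$$\lambda=D(z)\ge\|v*y\|\ge\|y\|+1=D(z-v)+1.$$
Also $\lambda\ge(2n-1)\gamma$, so $\|z\|\le\frac34\lambda$ by \eqref{E:n}.
Finally, $w*(-Tv)\in W$, and Lemma \ref{L:prod}(a) gives
\begin{align*}
\|z*(-Tv)*(-z)\|&\le2aL+\|u_n*w*(-Tv)*(-u_n)*(-w)\|\\
&\le2aL+\Phi(n)\le\lambda+2aL+\gamma/4<\lambda+\delta T.
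\end{align*}
This is (F2). By Proposition \ref{P:crit}, $(Y,\|\cdot\|)$ contains an
infinite equilateral set.
\end{proof}

\end{document}
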